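\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\ju}{\langle u\rangle}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\Lb}{\underline L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\dd}{\mathsf d}
\newcommand{\bg}{\mathring}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\title{Stability of Minkowski space-time and of Einstein--Rosen waves\\
under translation-invariant perturbations of finite energy}
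\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Minkowski space-time, and every Einstein--Rosen wave with smooth compactly supported data of any size, is nonlinearly stable among vacuum space-times with a space-like translation Killing field. The perturbations need not be polarized, rotationally symmetric or compactly supported. They are small in a norm with the decay of finite energy, which is the weakest decay the constraints allow. The developments are causally geodesically complete, and the gradient of the wave map decays at the linear rate. In $2+1$ dimensions the curvature is quadratic in this gradient. We use this to recover the metric from transport equations along the scaling vector field.
\end{abstract}

\section{Introduction}

This paper concerns the global behaviour of vacuum space-times with a space-like translation Killing field. Their metric can be written on $\R^{1+2}\times\R_{x^3}$ as
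$$\mathbf g=e^{-2\phi}g+e^{2\phi}(dx^3+\mathcal A)^2,\qquad d\mathcal A=e^{-4\phi}*_gd\varpi,$$
and the vacuum equations become (see \cite{Mon})
\begin{equation}\label{sys}
\left\{\begin{array}{l}
(\phi,\varpi)\text{ is a wave map into }\mathbb H^2=(\R^2,\,2d\phi^2+\frac12e^{-4\phi}d\varpi^2),\\[2pt]
R_{\mu\nu}=2\partial_\mu\phi\,\partial_\nu\phi+\frac12e^{-4\phi}\partial_\mu\varpi\,\partial_\nu\varpi .
\end{array}\right.
\end{equation}
A solution is polarized if $\varpi$ is constant. All asymptotically flat data for \eqref{sys} are conjectured to have complete developments \cite{AGS}. Large data results are known when there is a second, rotational, symmetry \cite{BCM,AGS}. For expanding solutions over compact surfaces see \cite{CBM}. The stability theorems for asymptotically flat data in $3+1$ dimensions, from \cite{CK,LR} to the recent \cite{LOW,Shen}, do not apply to translation-invariant data.

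On $\R^2$ and without a second symmetry, the only global result we know is due to Huneau \cite{Hun}, following her exponential time result \cite{Hun0}. She proved that Minkowski space-time is stable under polarized perturbations for which the data of $\phi$ are compactly supported and small in $H^{27}\times H^{26}$. She also remarked that her proof extends to the unpolarized case. Here we replace compact support by the decay of finite energy, and we replace Minkowski space-time by an Einstein--Rosen wave of arbitrary size.

\subsection{Einstein equations in a moving frame}

The plane $\mathbb H^2$ is a Lie group with a left-invariant metric. Its Lie algebra has an orthonormal basis with $[\mathsf e_1,\mathsf e_2]=\sqrt2\,\mathsf e_2$, and its Maurer--Cartan form is $(\sqrt2\,d\phi,\,e^{-2\phi}d\varpi/\sqrt2)$. Let $m$ be the Minkowski metric, and write $g=m_{ab}\theta^a\theta^b$, with dual frame $e_a$ and connection forms $\omega_{ab}=-\omega_{ba}$. We write the pull-back of the Maurer--Cartan form as $\psi\theta=\psi_a\theta^a$. For a triple $\xi=(\xi_a)$ we set $\nabla_a\xi_b=e_a\xi_b-\omega^c{}_b(e_a)\xi_c$ and $\Div\xi=\nabla^a\xi_a$. Then \eqref{sys} is equivalent to
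\begin{equation}\label{frame}
\begin{gathered}
d\theta+\omega\wedge\theta=0,\qquad d\omega+\omega\wedge\omega=\cR,\\
\Div\psi=\ad^*_{\psi^a}\psi_a,\qquad \nabla_a\psi_b-\nabla_b\psi_a+[\psi_a,\psi_b]=0 .
\end{gathered}
\end{equation}
Here $\ad^*_XY\cdot W=Y\cdot[X,W]$. Because the dimension is three, the curvature is explicit:
\begin{equation}\label{curv}
\cR_{ab}=\tfrac12\epsilon_{abe}\epsilon_{cdf}T^{ef}\theta^c\wedge\theta^d,\qquad
T_{ab}=\psi_a\cdot\psi_b-\tfrac12m_{ab}\,\psi^c\cdot\psi_c .
\end{equation}

We fix the gauge by choosing a vector field $Y$ and prescribing $\theta(Y)=y$ and $\omega(Y)=\beta$, in the manner of Friedrich's gauge source functions \cite{Fri}. This gives the reduced system
\begin{equation}\label{red}
\begin{gathered}
\cL_Y\theta=dy+\omega y-\beta\theta,\qquad \cL_Y\omega=d\beta+[\omega,\beta]+\iota_Y\cR,\\
\Div\psi=\ad^*_{\psi^a}\psi_a,\qquad \nabla_0\psi_i-\nabla_i\psi_0+[\psi_0,\psi_i]=0\quad(i=1,2).
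\end{gathered}
\end{equation}
It is symmetric hyperbolic with respect to any space-like surface that $Y$ crosses towards the future. We use the standard theory of such systems \cite{Kato,Maj}: local existence and uniqueness, stability on compact domains, and continuation of smooth solutions while they stay bounded in $C^1$ and hyperbolicity is uniform. The next statement is proved in Appendix \ref{appA}.

\begin{prp}\label{constr}
Suppose that a solution of \eqref{red} satisfies, on the initial surface, $\theta(Y)=y$, $\omega(Y)=\beta$ and the tangential parts of the first, second and fourth equations of \eqref{frame}. Then it satisfies the gauge conditions and \eqref{frame} in the domain of dependence.
\end{prp}

\subsection{The initial data}

Let $\bg\phi$ be a radial solution of the flat wave equation on $\R^{1+2}$, with smooth data supported in $r\le R$. No smallness is assumed. The associated Einstein--Rosen wave is the polarized solution
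\begin{equation}\label{ER}
\bg g=e^{2\gamma}(-dt^2+dr^2)+r^2d\vartheta^2,\qquad
\gamma=r^2\int_0^1s\,\big((\partial_t\bg\phi)^2+|\nabla\bg\phi|^2\big)(t,sx)\,ds .
\end{equation}
We give it the coframe $\bg\theta^0=e^\gamma dt$, $\bg\theta^i=dx^i+(e^\gamma-1)\frac{x^i}{r}dr$. For $r\ge R+|t|$, $\gamma$ equals a constant $\gamma_\infty$ and $\bg g$ is a flat cone. Its deficit angle $2\pi(1-e^{-\gamma_\infty})$ can take any value in $[0,2\pi)$. Minkowski space-time is the case $\bg\phi=0$.

An initial data set consists of a metric $\bar g$ and a second fundamental form $K$ on $\R^2$, and Cauchy data for $(\phi,\varpi)$. We take them smooth and satisfying the constraint equations. Let $h$ and $k$ be the differences between $(\bar g,K)$ and their values for \eqref{ER}. Let $\psi-\bg\psi$ stand for the differences of the normal and Cartesian components of the Maurer--Cartan forms. Denote by $\|F\|_{l^pH^n}$ the $l^p$ norm of the sequence formed by $\|F\|_{H^n(|x|<2)}$ and $\|F(2^j\cdot)\|_{H^n(1/2<|x|<2)}$, $j\ge1$. The size of the perturbation is
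\begin{equation}\label{size}
\begin{split}
\dd={}&\|\jx(\psi-\bg\psi)\|_{l^2H^7}+\|h\|_{l^\infty H^8}+\|\jx k\|_{l^\infty H^7}\\
&+\|\jx^{-1}h(x,\cdot)\|_{l^1H^8}+\|k(x,\cdot)\|_{l^1H^7}.
\end{split}
\end{equation}
The first term is equivalent to $\sum_{|I|\le7}\|\jx^{|I|}\partial^I(\psi-\bg\psi)\|_{L^2}$. The tensors $h$ and $\jx k$ need not decay, so the deficit angle and the linear momentum may change. The last two terms only involve radial components; they say that the coordinate rays are asymptotically space-time geodesics.

The data used in \cite{Hun0,Hun} have $\dd$ small, with $\bg\phi=0$. Indeed, for them $h$ and $\jx k$ are multiples of $r^2d\vartheta^2$ up to terms decaying like $r^{-1}$.

There are also data with no decay beyond \eqref{size}, near any wave \eqref{ER}. Perturb the wave map data in $r>R$, in any way that makes $\|\jx(\psi-\bg\psi)\|_{l^2H^{10}}$ small. With $s=e^{\gamma_\infty}r$, take there $\bar g=ds^2+a^2d\vartheta^2$ and $K=2ak_1\,ds\,d\vartheta+a^2k_2\,d\vartheta^2$. The constraints become ordinary differential equations in $s$:
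$$a''=-a\big(k_1^2+\tfrac12|\psi|^2\big),\qquad (a^2k_1)'=a\,\psi_0\cdot\psi_\vartheta,\qquad (ak_2)'=\partial_\vartheta k_1-a\,\psi_0\cdot\psi_s,$$
where $|\psi|^2=|\psi_0|^2+|\psi_s|^2+a^{-2}|\psi_\vartheta|^2$. The sources are quadratic, hence dyadically summable. By Gronwall's inequality $a'-e^{-\gamma_\infty}$ and $ak_2$ are small, and $sk_1$ is small in $l^1$, together with the required derivatives. So $\dd$ is small.

\subsection{Some basic tools}\label{tools}

We fix $\sigma=\frac38$ and $\kappa=\frac14$, so that $\kappa<\sigma<\frac12$ and $2\sigma=\frac12+\kappa$.

\paragraph{Weights and frames.} Let $u=t\,U_0(r/t)$, where $U_0$ is smooth and even, $|U_0'|\le1$, $U_0(y)=1-y$ for $y\ge\frac14$, and $\frac34\le U_0\le1$ on $[0,\frac14]$. Set
$$z=\frac{\ju}{t},\qquad \ell=\sqrt{t\ju},\qquad \tau=\log t+\frac1{100}\,\frac{u}{\ju}\,z^\kappa .$$
With $L=\partial_t+\partial_r$ and $\Lb=\partial_t-\partial_r$, we use for $r\ge t/4$ the boosted null frame
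$$n_+=z^{-1/2}L,\qquad n_-=z^{1/2}\Lb,\qquad n_\circ=r^{-1}\partial_\vartheta .$$
Thus $m_{+-}=-2$, $m_{\circ\circ}=1$, $\ell n_+=tL$ and $\ell n_-=\ju\Lb$. A direct computation gives $\ell n_+\tau\sim1$ and $\ell n_-\tau\sim z^\kappa$.

We regard frame indices as Cartesian indices. Then $\psi$, $\omega$, the form $\eta^a=\theta^a-dx^a$ and the matrix $E$ given by $e_a=E_a^\mu\partial_\mu$ are tensors on Minkowski space. Their components are taken in the frame $(n_+,n_-,n_\circ)$. For instance $\psi_+=n_+^a\psi_a$, and we write $e_+=n_+^ae_a$.

For $r\le t/2$ we use instead a constant null frame. There $z\sim1$, no component is distinguished, and $d\tau$ is uniformly time-like. The inequalities below then hold without using any structure, so we write the computations only for $r\ge t/4$.

\paragraph{Vector fields.} The letter $Z$ denotes any of $\partial_a$, $\Omega_{ab}=x_a\partial_b-x_b\partial_a$ and $S=x^a\partial_a$. In this paragraph $O(\cdot)$ includes the same bound on all $Z$ derivatives. The fields $Z$ and the fields $tL,\ju\Lb,\partial_\vartheta$ are combinations of each other with $O(1)$ coefficients. We have $S\tau\sim1$ and
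\begin{equation}\label{S}
S=\frac\ell2\Big(\frac{t+r}{t}\,n_++\frac u{\ju}\,n_-\Big).
\end{equation}
Writing $Z$ in polar coordinates, one finds
\begin{equation}\label{comm}
[Z,n_a]=O(1)n_a+\textstyle\sum_bO(z^{1/2})n_b .
\end{equation}
For the flat connection, $\ell\partial_{n_\pm}n_a=O(1)n_a$ and
\begin{equation}\label{flat}
\ell\partial_{n_\circ}n_+=O(1)n_\circ,\qquad \ell\partial_{n_\circ}n_-=O(z)n_\circ,\qquad \ell\partial_{n_\circ}n_\circ=O(z)n_++O(1)n_- .
\end{equation}
We write $D_Z$ for the Lie derivative acting on all indices, including frame indices. It commutes with flat derivatives. We write $|Z^kF|$ for the sum of the absolute values of the derivatives of the components of $F$ by at most $k$ fields $Z$.

\paragraph{Domains and norms.} For $0<\rho\le\frac1{10}$ and $t_0\ge100/\rho$, let $\tau_0=\log t_0$ and
$$\Omega=\{t\ge1,\ \tau\ge\tau_0,\ u\ge-\rho t\},\qquad \Omega_T=\Omega\cap\{\tau\le T\}\quad(T\ge\tau_0+1).$$
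The Riemannian metric $t^{-2}(dt^2+dx^2)+\ju^{-2}du^2$ has bounded geometry on $\Omega$. Its volume is comparable to $d\mathfrak m=dt\,dx/(t\ell^2)$, and the compact sets $\Omega_T$ are uniformly Lipschitz for it. For a weight $W$ we set
$$\|F\|_{k,W}=\sup_B\|W^{-1}Z^kF\|_{L^2(B\cap\Omega_T,\,d\mathfrak m)},$$
the supremum being over unit balls. We write $F=O_k(W)$ if $\|F\|_{k,W}\lesssim1$.

We cover $\Omega_T$, with bounded overlap, by \emph{cells}: subsets of diameter at most $\frac1{10}$ which are uniformly bi-Lipschitz to a ball. They define an equivalent norm. Boundedly many cells correspond to given dyadic values of $t$ and $\ju$. By the Sobolev inequality on cells, $F=O_{k+2}(W)$ implies $|Z^kF|\lesssim W$, and
\begin{equation}\label{prod}
O_{\max(k,2)}(W)\cdot O_k(W')=O_k(WW').
\end{equation}

An \emph{$\ep$-envelope} is a function $c:(0,\infty)\to(0,\ep]$ with
$$\int_0^\infty c(t)^2\,\frac{dt}t\le\ep^2,\qquad \Big|\log\frac{c(t)}{c(t')}\Big|\le\frac1{10}\Big|\log\frac t{t'}\Big| .$$
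In particular $c(t)\to0$ as $t\to\infty$. Used as a weight, $c$ means $c(t)$.

\subsection{Main result}

\begin{thm}\label{main}
Fix an Einstein--Rosen wave \eqref{ER}, possibly Minkowski space-time, and $\ep>0$. There is $\dd_0>0$ such that every initial data set with $\dd\le\dd_0$ has a maximal globally hyperbolic development in which both $g$ and $\mathbf g$ are future and past causally geodesically complete.

The future of the initial surface is the union of two regions. In the first, in the coordinates of \eqref{ER}, we have $|g-\bg g|+\jx|\psi-\bg\psi|\le\ep$. The second has coordinates ranging over a set $\Omega$. There, for an $\ep$-envelope $c$ and a constant $C$,
$$|(g-m)(n_a,n_b)|\le\ep,\qquad |Z\phi|+e^{-2\phi}|Z\varpi|\le Cc(t),\qquad
|\psi_0|+|\psi_1|+|\psi_2|\le\frac{C\,c(\ju)}{\sqrt{t\ju}} .$$
\end{thm}

\paragraph{Comments on Theorem \ref{main}}
\begin{itemize}
\item The case $\bg\phi=0$ contains the global existence statement of \cite{Hun}. It requires neither compact support nor polarization, and it uses $8$ derivatives of $\phi$ instead of $27$. We have not tried to minimize this number.
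\item The decay assumed on $\psi$ cannot be weakened. The Hamiltonian constraint reads $|\psi|^2=\bar R+2\det K$. If the last four terms of \eqref{size} are small, then $\det K$ is integrable, and the integrals of $\bar R$ over discs are bounded by the Gauss--Bonnet formula. So $\psi\in L^2$ necessarily.
\item The case $\bg\phi\neq0$ gives open sets of large data, with no second symmetry and with deficit angle as close to $2\pi$ as we wish, whose developments are complete.
\item The factor $(t\ju)^{-1/2}$ is the decay of the gradient of a free wave with such data. For compactly supported data, \cite{Hun} obtains more: faster decay inside the light cone, and coordinates in which $g$ tends to $m$ there. In our gauge $g$ only stays close to $m$.
\item We do not prove the conjecture of \cite{AGS} for arbitrary large data. Theorem \ref{main2} below is a sufficient condition for completeness which does not refer to any background solution.
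\end{itemize}

\subsection{Sketch of the proof}

Cauchy stability, applied at each dyadic scale, gives the solution up to a late time and in an exterior cone of aperture close to that of the light cone. Near the boundary of this region, an Einstein--Rosen wave of any size is close to Minkowski space-time when measured in the boosted frame. This reduces the theorem to a small data problem in $\Omega$.

In $\Omega$ we use the radial gauge $\theta(S)=x$, $\omega(S)=0$, with sources near the boundary. The metric is then obtained by integrating \eqref{curv} along rays, without loss of derivatives. The curvature is quadratic in $\psi$, so the condition $c\in L^2(dt/t)$ makes these integrals converge. The term $(\Lb\phi)^2$, which is the main obstacle in wave coordinates, is small in the boosted frame.

It remains to prove, with no loss, the bounds $\ell\psi_+=O(c)$ and $\ell\psi_-,\ell\psi_\circ=O(cz^\sigma)$. We cut the source of the wave equation into cells. For a piece located at $\ju\sim\mu$ we use the multiplier $S+3\mu\partial_t$. Each piece decays faster than $c$, which absorbs the small losses of the energy estimate.

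Several ingredients come from earlier work. The radial gauge is the classical one of Cartan, Fock and Schwinger. Related geodesic gauges are used for stability in \cite{Wang,LOW}, and \cite{LOW} also couples a wave equation to transport equations. The fields $\ell n_a$ are the edge-b vector fields of Hintz and Vasy \cite{HV}. We use Klainerman's vector fields, Alinhac's ghost weights \cite{Ali}, and a twisted energy-momentum tensor as in \cite{HW}. Envelopes go back to \cite{Tao}; square-summable ones are used for borderline decay in spherical symmetry in \cite{SW}.

\section{The background metric and the gauge}

We use two neighbourhoods of the boundary of $\Omega$:
$$\cO=\Omega\cap\big(\{\tau\le\tau_0+2\}\cup\{u\le-\rho t/4\}\big),\qquad
\cO'=\Omega\cap\big(\{\tau\le\tau_0+1\}\cup\{u\le-\rho t/2\}\big).$$
We set $f^Z=\psi_a\theta^a(Z)$.

\begin{df}
A smooth solution of \eqref{frame} defined near $\cO$ is $\ep$-admissible, with $\ep$-envelope $c$, if on $\cO$
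\begin{gather}
|Z^4\eta|+\ell|Z^4\omega|\le\ep z^{2\sigma},\qquad |Z^3f^{Z'}|\le cz^\sigma\quad\text{for all }Z',\label{A1}\\
\sum_j\ \sup_{2^j\le t\le2^{j+1}}z^{-2\sigma}\big(\ell^{-1}|Z^4(\eta(S))|+|Z^4(\omega(S))|\big)\le\ep,\label{A2}\\
\eta(S)=0,\qquad\omega(S)=0,\qquad x_a\eta^a=0\qquad\text{where }|u|\le1.\label{A3}
\end{gather}
\end{df}

\subsection{A change of variable}

In this subsection the coordinates of \eqref{ER} carry primes, and constants may depend on $\bg\phi$. Let $\cK=\{0\le t'\le T_1+(1-\varsigma)r'\}$. For any $T_1>0$ and $0<\varsigma<1$, Proposition \ref{ext} provides the development on $\cK$ when $\dd$ is small enough.

\begin{prp}\label{adm}
Let $\ep>0$. There are $\rho,t_0,T_1,\varsigma$ and an identification of $\Omega$ with a subset of $\{t'>0\}$, such that $\cK$ contains $\{t'\ge0\}\setminus\Omega$ and a neighbourhood of $\cO$, with the following property. For $\dd$ small enough, the development on $\cK$ is $\ep$-admissible after a change of frame and a compactly supported change of coordinates.
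\end{prp}

\begin{proof}
\emph{The background.} Let $q=t'-r'$. The free wave satisfies $|Z^k\bg\phi|\lesssim\langle t'+r'\rangle^{-1/2}\langle q\rangle^{-1/2}$ for all $k$ \cite[Section 6.2]{Hor}. By \eqref{ER}, $|Z^k(\gamma/r'^2)|\lesssim t'^{-4}$ for $r'\le t'/2$ and $t'\ge1$. We integrate $(\partial_{t'}+\partial_{r'})\gamma=r'\big((\partial_{t'}+\partial_{r'})\bg\phi\big)^2$ along outgoing rays. This shows that $\gamma$ has a limit $\Gamma(q)$ along them, with
$$|Z^k(\gamma-\Gamma)|\lesssim(t'\langle q\rangle)^{-1}\quad(r'\ge t'/4),\qquad
|(\langle q\rangle\partial_q)^k\Gamma|\lesssim\langle q\rangle^{-2}\quad(q\ge-R).$$
Moreover $\gamma=\Gamma=\gamma_\infty$ for $q\le-R$.

Let $\Gamma_1$ be $\Gamma$ cut off smoothly between $q=t_0/20$ and $q=t_0/10$, so that it vanishes for larger $q$. We keep $\vartheta$ and define
$$t+r=t'+r'+a,\qquad t-r=q+a-\int_q^\infty(e^{2\Gamma_1}-1).$$
The constant $a$ is chosen so that $q=-R$ corresponds to $t-r=10^3$. It is bounded independently of $t_0$. For $t_0$ large these are coordinates on $\{t\ge t_0/4,\ u\ge-2\rho t\}$. Near the axis they differ from the old ones by a time translation. The old and new fields $Z$ are combinations of each other with $O(1)$ coefficients, and
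$$\bg g=e^{2(\gamma-\Gamma_1)}(-dt^2+dr^2)+r'^2d\vartheta^2,\qquad r-r'=\frac12\int_q^\infty(e^{2\Gamma_1}-1).$$

Take the coframe $(e^{\gamma-\Gamma_1}dt,\,e^{\gamma-\Gamma_1}dr,\,r'd\vartheta)$, rotated by $\vartheta$ to Cartesian axes. Then $\eta$ is diagonal in the frame $n_a$, with entries $e^{\gamma-\Gamma_1}-1$ (twice) and $r'/r-1$. The connection is determined algebraically by $\theta$ and $d\theta$. Since $z\ge1/t$, we get on $\cO$
$$|Z^k\eta|+\ell|Z^k\omega|\lesssim t^{-1}+z\mathbf 1_{u\le0}\lesssim\rho^{1-2\sigma}z^{2\sigma},\qquad
|Z^kf^Z|\lesssim t_0^{\sigma-1/2}z^\sigma .$$
In the flat zone $u\le10^3$ we have $\psi=0$. There $\eta$ and $\omega$ are multiples of $d\vartheta$, and the three identities \eqref{A3} hold. Only boundedly many terms of \eqref{A2} are therefore nonzero. Choosing $\rho$ small and $t_0$ large, the background satisfies \eqref{A1} and \eqref{A2} with a factor $\frac12$ to spare, for the envelope $c_1=\frac\ep{10}\min(t/t_0,t_0/t)^{1/10}$.

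\emph{The perturbation.} Now fix $T_1$ large and $\varsigma$ small so that $\cK$ has the stated properties and contains $\{t_0/4\le t\le20t_0,\ |u|\le10^3\}$. Apply the same change of coordinates and frame to the solution of Proposition \ref{ext}. The parameters are now fixed, so $z$ is bounded below on $\cO$ and the powers of $z$ play no role.

In the flat zone the change of frame depends only on $\vartheta$. The old and new scaling fields differ there by a constant combination of $\partial_{t'}$ and $\partial_{r'}$, which contributes $O(2^{-j}\dd)$ to the $j$-th term of \eqref{A2}. Hence \eqref{extest} gives \eqref{A1} and \eqref{A2} for small $\dd$, with room to spare, and with
$$c(t)=c_1(t)+C\sum_j2^j|\psi-\bg\psi|_j\,\min(2^{-j}t,2^j/t)^{1/10}.$$
By Young's inequality this is an $\ep$-envelope when $\dd$ is small.

\emph{The identities \eqref{A3}.} For $p$ in the annulus $\Sigma=\{t=t_0,\ |u|\le10\}$, rotate the frame slightly so that $v=p^ae_a$ satisfies $g(v,\partial_i)=p_i$ for $i=1,2$. The background satisfies this already. Rotations move $v$ in the plane $v^\perp$, which does not contain the normal to $\Sigma$. So the implicit function theorem applies.

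For $\frac14\le\lambda\le20$, give the coordinates $\lambda p$ to the point $\exp_p((\lambda-1)v)$, and transport the frame parallelly along these geodesics. Then $\theta(S)=x$ and $\omega(S)=0$. The form $x_a\eta^a$ vanishes at the points of $\Sigma$, and \eqref{red} gives
\begin{equation}\label{gauss}
\cL_S(x_a\eta^a)=x_a\eta^a .
\end{equation}
So it vanishes identically. For the background this change of coordinates and frame is the identity. By \eqref{extest} it tends to the identity in $C^5$ as $\dd\to0$. We cut it off outside a neighbourhood of $\cO\cap\{|u|\le1\}$. This alters $(\theta,\omega,\psi)$ by $o(1)$ in $C^4$ on a fixed compact set, so \eqref{A1} and \eqref{A2} persist.
\end{proof}

\subsection{The radial gauge}

Consider an $\ep$-admissible solution. Let $\chi$ equal $1$ near $\cO'$ and $0$ on $\Omega\setminus\cO$. We build it from functions of $\tau-\tau_0$ and $u/(\rho t)$, so that its $Z$ derivatives are bounded by absolute constants. From the given solution we define $\alpha=\chi\,\eta(S)$ and $\beta=\chi\,\omega(S)$. We then solve \eqref{red} in $\Omega$ with
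\begin{equation}\label{gauge}
Y=S,\qquad\theta(S)=x+\alpha,\qquad\omega(S)=\beta .
\end{equation}

The given solution solves this system on $\cO'$. The cones $u=-\rho't$, for $\rho/2\le\rho'\le\rho$, are tangent to $S$. They are space-like because $\ell n_\pm(u+\rho't)\sim\ju$ on them. So the part $u\le-\rho t/2$ is not influenced by the rest of $\Omega$. Local existence on the discs $\{\tau=T,\ u\ge-\frac34\rho t\}$, local uniqueness and Proposition \ref{constr} therefore extend the solution of \eqref{frame} from $\cO'$ to sets $\cO'\cup\Omega_T$. This continues as long as the solution stays bounded in $C^1$, with $\theta$ uniformly invertible and $d\tau$ uniformly time-like. By \eqref{gauss}, the identities \eqref{A3} hold in all of $\Omega_T\cap\{|u|\le1\}$.

\subsection{Second version of Theorem \ref{main}}

Let $\cM$ be the sum of the norms $\|\cdot\|_{3,W}$ of the components of $\eta$ and $\ell\omega$, with the weights
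\begin{equation}\label{table}
W=\begin{cases}
1&\text{for }\eta_\circ(n_\circ)\text{ and }\ell\omega_{+\circ}(n_\circ),\\
z^{2\sigma}&\text{for }\ell\omega_{-\circ}(n_a),\quad a=+,-,\circ,\\
z^\sigma&\text{for the other independent components.}
\end{cases}
\end{equation}
For a covector $\xi$ let
$$[\xi]_k=\|\ell\xi_+\|_{k,c}+\|\ell\xi_-\|_{k,cz^\sigma}+\|\ell\xi_\circ\|_{k,cz^\sigma},
\qquad\text{and set}\quad\cN=[\psi]_3+\sum_Z\|f^Z\|_{2,c}.$$

\begin{thm}\label{main2}
There are absolute constants $\ep_*$ and $C$ with the following property. If $\ep\le\ep_*$, then for any $\rho$ and $t_0$ the restriction to $\cO'$ of an $\ep$-admissible solution extends to a smooth solution of \eqref{frame} on $\Omega$. It satisfies $\cM\le C\ep$ and $\cN\le C$ for all $T$. Causal geodesics of $g$ and $\mathbf g$ starting in $\Omega$ are future complete, and
\begin{equation}\label{sharp}
|\psi_0|+|\psi_1|+|\psi_2|\le C(\rho,t_0)\,c(\ju)\,\ell^{-1}.
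\end{equation}
\end{thm}

\section{Bootstrap assumptions and proof of Theorem \ref{main}}

From here to the end of Section \ref{secgeo}, implicit constants are absolute and $\ep$ is small.

\subsection{Bootstrap assumptions and first consequences}

We assume that the solution exists on $\Omega_T$ and that
\begin{equation}\label{boot}
\cM\le\ep^{1/2},\qquad\cN\le\ep^{-1/4}.
\end{equation}
The fields $\ell e_a$ are combinations of the fields $Z$, so \eqref{A1} gives $\ell|Z^3\psi|\lesssim cz^\sigma$ on $\cO'$. Thus \eqref{boot} holds strictly for $T=\tau_0+1$.

Since $E=(I+\eta)^{-1}$, the components of $E-I$ obey the same bounds as those of $\eta$. Likewise $\omega_{ab}(e_c)$ obeys the same bound as $\omega_{ab}(n_c)$. As $\kappa<\sigma$, it follows that
\begin{equation}\label{dtau}
\ell e_+\tau\sim1,\qquad\ell e_-\tau\sim z^\kappa,\qquad|\ell e_\circ\tau|\lesssim\cM z^\sigma .
\end{equation}
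In particular $d\tau$ is time-like. We also have
\begin{equation}\label{du}
\ell e_-u\sim\ju,\qquad|\ell e_+u|+|\ell e_\circ u|\lesssim\cM z^\sigma|u| .
\end{equation}
Only the factor $|u|$ for $|u|\le1$ needs an argument. On $u=0$, \eqref{A3} gives $e_+=n_+$ and $x_adx^a(e_\circ)=0$. So $e_+u=e_\circ u=0$ there, and we conclude with the $C^1$ bound on $E-I$.

\subsection{Proof of Theorems \ref{main2} and \ref{main}}

Followed backwards, the rays accumulate on the cone $u=0$. We therefore need bounds on thin slabs around it. Define
$$\|F\|^\sharp_W=\sup_{0<\delta\le1}\ \sup_{t_1}\ \delta^{-1/2}\|W^{-1}F\|_{L^2(\Omega_T\cap\{|u|\le\delta,\ t_1\le t\le2t_1\},\,d\mathfrak m)},$$
and $[\xi]^\sharp_k=\|Z^k(\ell\xi_+)\|^\sharp_c+\|Z^k(\ell\xi_\circ)\|^\sharp_{cz^\sigma}$. The Sobolev inequality in $u$, at fixed $(\tau,\vartheta)$, gives
\begin{equation}\label{trace}
\|F\|^\sharp_W\lesssim\|F\|_{0,W}+\textstyle\sum_a\|\ell n_aF\|_{0,W}.
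\end{equation}

\begin{prp}\label{prppsi}
Under \eqref{boot}, $\cN+[\psi]^\sharp_3\lesssim1$.
\end{prp}

\begin{prp}\label{prpmet}
Under \eqref{boot}, $\cM\lesssim\ep$.
\end{prp}

\begin{prp}\label{prpgeo}
Suppose that these bounds hold for all $T$. Then \eqref{sharp} holds, and causal geodesics of $g$ and $\mathbf g$ starting in $\Omega$ are future complete.
\end{prp}

These propositions are proved in Sections \ref{secpsi}, \ref{secmet} and \ref{secgeo} respectively.

\begin{proof}[Proof of Theorem \ref{main2}]
The norms $\cM$ and $\cN$ are continuous in $T$, and Propositions \ref{prppsi} and \ref{prpmet} improve \eqref{boot}. For bounded $T$ these norms control the solution in $C^1$, the inverse of $\theta$, and \eqref{dtau}. So the solution extends to $\Omega$, and Proposition \ref{prpgeo} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We decrease $\ep$ if necessary and apply Proposition \ref{adm}. On $\{t'\ge0\}$ we take the solution of Theorem \ref{main2} in $\Omega$, and the solution on $\cK$ outside $\Omega$. They agree on $\cO'$. Since the domain is contractible, we recover $(\phi,\varpi)$ and $\mathcal A$ by integration.

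Future-directed causal curves cross $\partial\Omega$ only inwards, and $\tau$ is a time function on $\Omega$ with compact sublevel sets. On $\cK$, in the coordinates of Proposition \ref{ext}, causal curves have bounded speed and $|dr'/dt'|\le1+C\dd$. So every past-inextendible causal curve reaches $t'=0$. Also, every future-inextendible one enters $\Omega$, because $(1+C\dd)(1-\varsigma)<1$.

We have thus built a globally hyperbolic future development which is future causally complete. The same argument applies to the past. A causally complete development has no proper extension, so it is the maximal one. The estimates follow from \eqref{extest}, Theorem \ref{main2} and the Sobolev inequality.
\end{proof}

\section{Structure of the equations}

We normalize each occurrence of $\xi$, $\omega$ or $\partial$ by a factor $\ell$. We call a component \emph{good} if its bound then carries a factor $z^\sigma$. For a covector $\xi$ controlled by $[\xi]_k$, \eqref{table} and \eqref{flat} show that the only components which are not good are
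\begin{equation}\label{bad}
\xi_+,\qquad(\partial_{n_a}\xi)_+,\qquad\eta_\circ(n_\circ),\qquad(E-I)_{\circ\circ},\qquad\omega_{+\circ}(n_\circ)=-\omega_{\circ+}(n_\circ).
\end{equation}
By \eqref{comm} and $\sigma<\frac12$, applying $D_Z$ does not enlarge this list. For the same reason $[\xi]_k\sim\sum_{|I|\le k}[D_Z^I\xi]_0$. The metric $m$ pairs $+$ with $-$, and $\circ$ with $\circ$. In particular the contraction of two such covectors is good.

\begin{lm}\label{struct}
Let $1\le k\le3$ and $[\xi]_k\le1$. Let $C_Z=2$ for $Z=S$ and $C_Z=0$ otherwise. Let $J$ be either $\xi_a\eta^a$ or $\xi_a(D_Z\eta)^a$. Then
$$\ell^2(\Div\xi-\partial^a\xi_a),\qquad\ell^2\big(\Div D_Z\xi-(Z+C_Z)\Div\xi\big),\qquad\ell J,\qquad\ell^2dJ$$
are all $O_{k-1}(\cM cz^\sigma)$.
\end{lm}

\begin{proof}
We have
$$\Div\xi-\partial^a\xi_a=m^{ab}(E-I)_a^\mu\partial_\mu\xi_b-m^{ab}m^{cd}\omega_{cb}(e_a)\xi_d .$$
In the first term, $(E-I)_{\circ\circ}$ multiplies $(\partial_{n_\circ}\xi)_\circ$, which is good. In the second, a component of $\omega$ from \eqref{bad} has $c\in\{+,\circ\}$, so it multiplies $\xi_-$ or $\xi_\circ$. The commutator is, up to sign, the same expression with $D_Z$ applied to $E$ and to $\omega(e_\cdot)$.

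In $\xi_a\eta^a$, the component $\eta_\circ(n_\circ)$ multiplies $\xi_\circ$. By \eqref{frame},
$$d(\xi_a\eta^a)=d\xi_a\wedge\eta^a-\xi_a\,\omega^a{}_b\wedge\theta^b,$$
and each product has a good factor for the same reasons. For $\xi_a(D_Z\eta)^a$, replace $\eta$ and $\omega\wedge\theta$ in this formula by their $D_Z$ derivatives.

In all cases $\eta$, $\omega$ and $\xi$ are each differentiated at most once. We conclude with \eqref{prod}.
\end{proof}

\section{Weighted energy estimate}

\begin{prp}\label{linear}
Assume \eqref{boot} and let $0\le k\le2$. Let a function $f$, a covector $\xi$ and a one-form $J$ be smooth on $\Omega_T$ and vanish near $\partial\Omega$. Suppose that
$$df=\xi\theta+J,\qquad\Div\xi=G .$$
Then
$$\|f\|_{k,c}+[\xi]_k+[\xi]_k^\sharp\lesssim\|\ell J\|_{k,cz^\sigma}+\|\ell^2dJ\|_{k,cz^\sigma}+\|\ell^2G\|_{k,cz^\sigma}.$$
\end{prp}

The triple $(Zf,\ D_Z\xi,\ \cL_ZJ+\xi_a(D_Z\eta)^a)$ solves a system of the same form. By Lemma \ref{struct}, its sources at order $k-1$ are bounded by the right-hand side above plus $\cM[\xi]_k$, and this last term is absorbed. The lower order terms in $[\xi]^\sharp_k$ are covered by \eqref{trace}. By induction it is enough to treat $k=0$, which we do in the rest of this section. Brackets $\langle\cdot,\cdot\rangle$ between forms, the symbol $\sharp$ on a form, and $\dv$ refer to $g$.

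\subsection{Decomposition of the source}

Set $w=t^{1/2}f$, $J'=t^{1/2}J$ and $\zeta=t^{1/2}(\xi\theta+\frac f{2t}dt)$. Using $dt=\theta^0-\eta^0$, we compute
\begin{equation}\label{twist}
\zeta=dw-J',\qquad\dv\zeta+\frac1t\zeta(e_0)-\frac3{4t^2}w=G',
\end{equation}
where
$$t^{-1/2}G'=G-\frac{\langle\eta^0,\xi\theta\rangle}t+\frac{\langle J,dt\rangle}{2t}
+f\Big(\frac{\dv\theta^0-\dv\eta^0}{2t}-\frac{4\eta^0(e_0)+\langle\eta^0,\eta^0\rangle}{4t^2}\Big).$$
In the null frame,
\begin{equation}\label{zero}
\eta^0=\frac t\ell(\eta^++z\eta^-),\qquad\omega^0{}_b=-\frac t{2\ell}(\omega_{-b}+z\,\omega_{+b}),\qquad e_0=\frac t{2\ell}(ze_++e_-).
\end{equation}
So $\frac\ell t\eta^0$ and $\frac{\ell^2}t\omega^0{}_b$ are $O_3(\cM z^\sigma)$. Since $\dv\theta^0=-m^{ab}\omega^0{}_b(e_a)$, this gives
\begin{equation}\label{Gp}
\ell^2t^{-1/2}|G'|\lesssim\ell^2|G|+\ell|J|+\cM z^\sigma(\ell|\xi|+|f|).
\end{equation}
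Let $\mathcal S$ be the norm of $(\ell J',\ell^2dJ',\ell^2G')$ in $\|\cdot\|_{0,t^{1/2}cz^\sigma}$.

Take a partition of unity $\chi_B$ subordinate to the cells, with bounded $Z$ derivatives. The system \eqref{twist} is a linear wave equation for $w$. Let $(w_B,\zeta_B)$ be its forward solution with sources $(\chi_BJ',\chi_BG')$. By uniqueness $w=\sum w_B$ and $\zeta=\sum\zeta_B$.

Let $\mu=\sup_B\ju$ and $\tau_B=\inf_B\tau$. We claim that on the support of $(w_B,\zeta_B)$
\begin{equation}\label{supp}
\tau\ge\tau_B,\qquad u\ge-2\mu,\qquad\mu\lesssim t .
\end{equation}
The first and last statements hold because $\tau$ is a time function. For the second, consider $F=u+2\mu-\mu e^{-\kappa(\tau-\tau_B)}$, which is nonnegative on $B$. On $\{F=0,\ \tau\ge\tau_B\}$ we have $\ju\sim\mu$ and $e^{-\kappa(\tau-\tau_B)}\gtrsim z^\kappa$. By \eqref{dtau} and \eqref{du}, there $\ell e_+F\gtrsim\mu z^\kappa$, $\ell e_-F\sim\mu$ and $|\ell e_\circ F|\lesssim\cM\mu z^\sigma$. So future-directed causal curves from $B$ cannot leave $\{F\ge0\}$, which proves \eqref{supp}.

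\subsection{Estimate for one piece}

We fix $B$ and drop it from the notation. Let
$$Q=\zeta\otimes\zeta-\frac12\Big(\langle\zeta,\zeta\rangle+\frac{3w^2}{4t^2}\Big)g,\qquad X=x^ae_a+3\mu e_0 .$$
By \eqref{S} and \eqref{supp},
$$X=\frac\ell2\Big(\frac{t+r+3\mu}te_++\nu e_-\Big),\qquad\nu=\frac{u+3\mu}{\ju}\sim1+\frac\mu{\ju}\lesssim\frac1z .$$
So $X$ is time-like. Set $P=\ell\zeta(e_+)$, $N=\ell\zeta(e_-)$, $A=\ell\zeta(e_\circ)$ and $V=A^2+\frac34zw^2$. The components of $\ell^2Q$ in the frame $e_a$ are
\begin{equation}\label{Q}
(++):P^2,\qquad(--):N^2,\qquad(+-):V,\qquad(+\circ):PA,\qquad(-\circ):NA,
\end{equation}
and $\ell^2(|Q_{\circ\circ}|+|\tr Q|)\lesssim|PN|+V$.

Let $\pi_{ab}=\nabla_aX_b-m_{ab}=(E-I)_{ab}+\omega_{bc}(e_a)X^c$. From \eqref{twist} and $Xt=t+3\mu-\eta^0(X)$ we obtain the identity
\begin{equation}\label{id}
\begin{split}
t\dv\big(t^{-1}Q(X,\cdot)\big)={}&G'\zeta(X)-dJ'(\zeta^\sharp,X)-\frac{3w}{4t^2}J'(X)\\
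&+Q^{ab}\pi_{ab}+\frac1t\Big(Q(\eta^{0\sharp},X)-\frac{3w^2}{4t^2}\eta^0(X)\Big)-\frac{3\mu}t\tr Q .
\end{split}
\end{equation}

\paragraph{The weight.} For any $\delta>0$, let
$$\Xi=\tau+\frac1{100}\Big(\log(u+3\mu)+\arctan\frac u\delta\Big),\qquad
\mathfrak q=z^\kappa+\frac1\nu+\frac{\delta\ju}{u^2+\delta^2}.$$
By \eqref{dtau} and \eqref{du}, we have $\ell e_+\Xi\sim1$, $\ell e_-\Xi\sim\mathfrak q$ and $|\ell e_\circ\Xi|\lesssim\cM z^\sigma$. The factor $|u|$ in \eqref{du} makes this uniform in $\delta$. The dominant energy condition gives $|Q(X,e_\circ)|\le Q(X,e_++e_-)$. Hence
\begin{equation}\label{bulk}
\ell^2Q(X,-\nabla\Xi)\gtrsim\cB:=\nu N^2+V+\mathfrak q\,(P^2+\nu V),\qquad\ell^2Q(X,-\nabla\tau)\gtrsim\nu N^2+V .
\end{equation}

\paragraph{The error terms.} Note that $X^\circ=0$ and $\nu z^{2\sigma}\lesssim\nu^{1/2}z^\kappa$. By \eqref{table},
$$|\pi_{--}|\lesssim\cM z^\sigma,\qquad|\pi_{-\circ}|+|\pi_{\circ-}|\lesssim\cM\nu^{1/2}z^\kappa,\qquad|\pi_{\circ\circ}|\lesssim\cM(1+\nu^{1/2}z^\kappa),$$
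and the components of $\pi$ with an index $+$ are $O(\cM\nu z^\sigma)$. Therefore
$$\ell^2|Q^{ab}\pi_{ab}|\lesssim\cM\Big(z^\sigma P^2+\nu^{1/2}z^\kappa|PA|+(1+\nu^{1/2}z^\kappa)(|PN|+V)+\nu z^\sigma(N^2+V)\Big)\lesssim\cM\cB,$$
where we used $|PN|\le\nu^{-1}P^2+\nu N^2$. By \eqref{zero}, the terms of \eqref{id} containing $\eta^0$ are bounded by
$$\ell^{-2}\cM z^\sigma(P^2+\nu V+\nu N^2)\lesssim\ell^{-2}\cM\cB .$$
Finally, since $\mu\lesssim t$, for every $\epsilon'>0$
$$\frac\mu t\,\ell^2|\tr Q|\le\epsilon'\nu^{-1}P^2+C_{\epsilon'}\frac\mu t(\nu N^2+V).$$

We multiply the current $t^{-1}Q(X,\cdot)$ by $W=\exp(-\Xi/50+C_1\mu e^{-\tau})$ and integrate its divergence over $\Omega_T$. The flux through $\tau=T$ has the favourable sign, and the volume form of $g$ is comparable to $t\ell^2d\mathfrak m$. We choose $\epsilon'$ small, then $C_1$ large, and use that $\cM$ is small. Then \eqref{bulk} absorbs the second line of \eqref{id}. The first line is supported in $B$, where $\nu\sim1$ and $\mathfrak q\gtrsim1$. The Cauchy--Schwarz inequality gives
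\begin{equation}\label{piece}
\int_{\Omega_T}W\cB\,d\mathfrak m\lesssim\mathcal S^2\sup_B\big(W\,t\,c^2z^{2\sigma}\big).
\end{equation}

\subsection{Summation}

Suppose that $t\sim2^j$ and $\mu\sim2^i$ on $B$, so that $0\le i\le j+1$. Let $B'$ be a cell located at $(t,u)$. By \eqref{supp} only the pieces with $2^j\lesssim t$ contribute on $B'$. We take $\delta\sim\ju$, so that $\mathfrak q\gtrsim1$ on $B'$. Then \eqref{piece} gives
$$\|P\|_{L^2(B')}+\Big(1+\frac{2^i}{\ju}\Big)^{1/2}\|(N,V^{1/2})\|_{L^2(B')}
\lesssim\mathcal S\,2^{j/2}c(2^j)\,2^{\sigma(i-j)}\Big(\frac t{2^j}\Big(1+\frac{\ju}{2^i}\Big)\Big)^{1/100}.$$
We first sum over $i$:
$$\sum_{i\le j+1}2^{\sigma(i-j)}\Big(1+\frac{\ju}{2^i}\Big)^{\frac1{100}}\lesssim\Big(\frac t{2^j}\Big)^{\frac1{100}},\qquad
\sum_i2^{\sigma(i-j)}\Big(1+\frac{\ju}{2^i}\Big)^{\frac1{100}}\Big(1+\frac{2^i}{\ju}\Big)^{-\frac12}\lesssim z^\sigma\Big(\frac t{2^j}\Big)^\sigma.$$
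Next, $2^{j/2}c(2^j)\lesssim t^{1/2}c(t)(2^j/t)^{2/5}$ and $\frac25>\sigma+\frac1{100}$. So the sums over $j$ converge, and the full solution satisfies
\begin{equation}\label{summed}
P=O_0(\mathcal St^{1/2}c),\qquad N,\ A,\ z^{1/2}w=O_0(\mathcal St^{1/2}cz^\sigma).
\end{equation}
On a slab $|u|\le\delta\le1$ we have $\mathfrak q\gtrsim1/\delta$. The same summation therefore bounds $P$ and $A$ in the corresponding norms $\|\cdot\|^\sharp$.

It remains to estimate $w$. In the coordinates $(\tau,u,\vartheta)$ we have $\ju\partial_u=\frac\ell2(n_-+O(z^\kappa)n_+)$. Since $dw=\zeta+J'$, we get $\ju\partial_uw=O_0(\mathcal St^{1/2}cz^\kappa)$. We integrate in $u$, starting from the region $z\sim1$ where \eqref{summed} controls $w$. The factor $z^\kappa$ is summable over dyadic values of $\ju\lesssim t$. Thus $\|f\|_{0,c}+\|f\|^\sharp_c\lesssim\mathcal S$.

Finally, $\frac\ell te_+t=O(1)$, while $\frac\ell te_-t$ and $\frac\ell te_\circ t$ are $O(z^\sigma)$. So the bounds on $\zeta$ and $f$ give $[\xi]_0+[\xi]^\sharp_0\lesssim\mathcal S$. By \eqref{Gp}, $\mathcal S$ is bounded by the right-hand side in Proposition \ref{linear} plus $\cM(\|f\|_{0,c}+[\xi]_0)$. This last term is finite and is absorbed. Proposition \ref{linear} follows.\qed

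\section{Estimates for the wave map}\label{secpsi}

We prove Proposition \ref{prppsi}. Note that $\cM\cN+\ep\cN^2\lesssim\ep^{1/4}$.

\subsection{Commuted equations}

By Cartan's formula and \eqref{frame}, $df^Z=\cL_Z(\psi\theta)+[f^Z,\psi\theta]$. That is,
$$df^Z=\xi^Z\theta+J^Z,\qquad\xi^Z=D_Z\psi+[f^Z,\psi],\qquad J^Z=\psi_a(D_Z\eta)^a .$$
We have $[\xi^Z]_2\lesssim\cN$. By Lemma \ref{struct}, $\ell J^Z$ and $\ell^2dJ^Z$ are $O_2(\cM\cN cz^\sigma)$, and
$$\Div\xi^Z=(Z+C_Z)\Div\psi+m^{ab}[e_af^Z,\psi_b]+[f^Z,\Div\psi]+\ell^{-2}O_2(\cM\cN cz^\sigma).$$
Both $\Div\psi=\ad^*_{\psi^a}\psi_a$ and $m^{ab}[e_af^Z,\psi_b]$ are contractions of two covectors, hence good. So $\ell^2\Div\psi=O_3(\ep\cN^2cz^\sigma)$ and $\ell^2\Div\xi^Z=O_2(cz^\sigma)$.

Let $\tilde\chi$ vanish near $\partial\Omega$ and equal $1$ outside $\cO'$, with bounded $Z$ derivatives. We apply Proposition \ref{linear} to each Lie algebra component of $(\tilde\chi f^Z,\tilde\chi\xi^Z)$. The sources are
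$$J=\tilde\chi J^Z+f^Zd\tilde\chi,\qquad dJ=\tilde\chi\,dJ^Z+\xi^Z\theta\wedge d\tilde\chi,\qquad G=\tilde\chi\Div\xi^Z+\langle d\tilde\chi,\xi^Z\theta\rangle .$$
On $\cO'$ we have $|Z^2f^Z|+\ell|Z^2\xi^Z|\lesssim cz^\sigma$ by \eqref{A1}. Hence
\begin{equation}\label{fZ}
\|f^Z\|_{2,c}+[\xi^Z]_2+[\xi^Z]_2^\sharp\lesssim1 .
\end{equation}
In particular $\ell n_af^Z=O_2(c)$. By \eqref{prod} and \eqref{trace}, the covector $[f^Z,\psi]$ is then $O(\ep\cN)$ in both $[\cdot]_2$ and $[\cdot]^\sharp_2$. So $[D_Z\psi]_2+[D_Z\psi]_2^\sharp\lesssim1$.

\subsection{The undifferentiated field}

It remains to prove $[\psi]_0\lesssim1$. We have $\psi_b=(\psi\theta)(n_b)-\psi_a\eta^a(n_b)$, and the last term is controlled by Lemma \ref{struct}. The fields $\ell n_a$ and $z^{-1/2}\ell n_\circ$ are bounded combinations of the fields $Z$. So \eqref{fZ} gives the required bounds for $\psi_+$ and $\psi_\circ$, and for all components in $r\le t/2$.

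For $\psi_-$ we use the following identity, valid for any covector on $\R^{1+2}$:
$$\psi_a=x_a\,\partial^b\psi_b+x^b(\partial_b\psi_a-\partial_a\psi_b)-(D_S\psi)_a-m^{bc}(D_{\Omega_{ab}}\psi)_c .$$
We contract it with $\ell n_-^a=\ju\Lb^a$. The flat curl of $\psi$ equals $d(\psi\theta)-d(\psi_a\eta^a)$, and $[\psi_a,\psi_b]$ is good by antisymmetry. By Lemma \ref{struct}, the flat divergence and curl are therefore $\ell^{-2}O_0(cz^\sigma)$. By \eqref{S} the components of $x$ are $O(\ell)$. This takes care of the first two terms.

For the last two, the Cartesian components of any covector satisfy
$$\ju|\xi_a|\lesssim\ell\big(z|\xi_+|+z^{1/2}|\xi_\circ|+|\xi_-|\big).$$
We apply this to $\xi=D_Z\psi$ and obtain $\ell\psi_-=O_0(cz^\sigma)$. Hence $[\psi]_3\lesssim1$. With \eqref{trace} for the terms of order at most two, also $[\psi]^\sharp_3\lesssim1$. This proves Proposition \ref{prppsi}.\qed

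\section{Estimates for the frame and the connection}\label{secmet}

We prove Proposition \ref{prpmet}. Fix a cell $B$, and choose $s_0\le0$ with $e^{s_0}B\subset\{\tau_0\le\tau\le\tau_0+1\}$. For $s_0\le s\le0$ we have $e^sB\subset\Omega_T$. With $H_s(x)=e^sx$, define on $B$
$$\eta^s=e^{-s}H_s^*\eta,\quad\omega^s=H_s^*\omega,\quad\psi^s=e^s\psi\circ H_s,\quad\alpha^s=e^{-s}\alpha\circ H_s,\quad\beta^s=\beta\circ H_s,$$
where the pull-back does not act on frame indices. Let $\theta^s=dx+\eta^s$. Then \eqref{red} and \eqref{gauge} become ordinary differential equations in $s$:
\begin{equation}\label{ode}
\partial_s\omega^s=\iota_S\cR^s+d\beta^s+[\omega^s,\beta^s],\qquad
\partial_s\eta^s+\eta^s=\omega^s(x+\alpha^s)+d\alpha^s-\beta^s\theta^s .
\end{equation}
All norms in this section are taken on $B$, with the frame and weights of $B$. Let $M(s)$ be the norm of $(\eta^s,\ell\omega^s)$ defined by \eqref{table}.

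\subsection{Effect of the dilation}

Let $\delta=z(p)/z(e^sp)\le1$, which is essentially constant for $p\in B$. Consider a component with lower indices, and let $j$ be the number of indices $-$ minus the number of indices $+$. Passing from $e^sp$ to $p$ has the following effects.
\begin{itemize}
\item Components of $\ell\psi$ and $\ell\omega$ are multiplied by $\delta^{(1+j)/2}$, and components of $\eta$ by $\delta^{j/2}$.
\item $L^2$ norms are multiplied by $\delta^{-1/2}$.
\item A field $Z$ on $B$ corresponds to $Z$ or $e^sZ$ on $e^sB$.
\end{itemize}
If $e^sB$ meets $\{|u|>1\}$, then $\delta\sim1$ and all bounds carry over. Otherwise $e^sB$ lies in a slab $|u|\le\min(1,C\delta)$, on which $\alpha=\beta=0$. We draw three conclusions.

First, with $c_s=c(e^st)$,
\begin{equation}\label{psis}
\ell\psi_+^s=O_3(c_s),\qquad\ell\psi^s_-,\ \ell\psi^s_\circ=O_3(c_sz^\sigma).
\end{equation}
In the slab case, the bound on $[\psi]_3^\sharp$ cancels the factor $\delta^{-1/2}$ for $\psi_+$ and $\psi_\circ$. This leaves the factors $1$ and $\delta^{1/2}\le\delta^\sigma$. For $\psi_-$ the total factor is $\delta\cdot\delta^{-1/2}\le\delta^\sigma$, and no slab estimate is needed.

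Second, by \eqref{A2}, $\alpha^s/\ell$ and $\beta^s$ are $O_4(b(s)z^{2\sigma})$, where $\sup b+\int b\,ds\lesssim\ep$.

Third, $M(s_0)\lesssim\ep$. To see this, note that $\eta^s(S)=\alpha^s$ and $\omega^s(S)=\beta^s$. By \eqref{S}, the values of these forms on $n_+$ are controlled by $b(s)$ and their values on $n_-$. So for all $s$ we need only consider the values on $n_-$ and $n_\circ$. At $s_0$ we use the pointwise bounds \eqref{A1}.

In the slab case, the exponent $(1+j)/2$ is $0$ for $\omega_{+\circ}(n_\circ)$. It is at least $1$ for $\omega_{-\circ}$, and at least $\frac12$ for the remaining components. For $\eta_-$ and $\eta_\circ$, the exponent $j/2$ is $0$ for $\eta_\circ(n_\circ)$ and at least $\frac12$ otherwise. Lastly $\eta_+^{s_0}$ is an $O(1)$ multiple of $\eta_-^{s_0}$, because $x^a\eta^{s_0}_a=0$. All these exponents are at least those of \eqref{table}.

\subsection{Integration along the rays}

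Assume that $M\le1$ on $[s_0,s]$. The components $T_{--}=|\psi_-|^2$, $T_{-\circ}=\psi_-\cdot\psi_\circ$ and $T_{-+}=|\psi_\circ|^2$ have two good factors. By \eqref{curv} these are the ones that occur in $\cR_{-\circ}$. Every other component of $T$ has a good factor, except $T_{++}$.

The component $T_{++}$ occurs only in $\cR_{+\circ}$, multiplied by $\theta^+\wedge\theta^\circ$. When this form is evaluated on $(S,n_-)$, it contains one of the good factors $\eta^+(n_-)$ or $\eta^\circ(n_-)$. By \eqref{psis}, the values of $\ell\,\iota_S\cR^s$ on $n_-$ and $n_\circ$ thus have norm $O(c_s^2)$ for the weights \eqref{table}. The terms containing $\beta^s$ have norm $O(b(s))$. So the norm of $\ell\omega^s$ is at most
$$C\ep+C\int_{s_0}^0\big(c_{s'}^2+b(s')\big)\,ds'\lesssim\ep .$$

In the second equation of \eqref{ode} we have $x^\circ=0$. So $\omega^s_{ab}(n_c)x^b$ is good unless $a=c=\circ$, and the right-hand side has norm $O(\ep)$ for the weights of $\eta$. The integrating factor $e^s$ gives the bound $O(\ep)$ for $\eta^s$. By continuity in $s$, $M(0)\lesssim\ep$. Since $B$ was arbitrary, Proposition \ref{prpmet} follows.\qed

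\section{$L^\infty$ estimates and geodesic completeness}\label{secgeo}

We prove Proposition \ref{prpgeo}. The bounds $\cM\lesssim\ep$ and $[\psi]_3\lesssim1$ hold pointwise, with one $Z$ derivative.

\subsection{The linear decay rate}

We have $c(t)\lesssim c(\ju)z^{-1/10}$. So \eqref{sharp} is already known for $r\le t/2$, and for the components $z^{1/2}\psi_+$ and $\psi_\circ$. It remains to treat $\underline\psi=z^{-1/2}\psi_-$. The last two equations of \eqref{frame} give
$$\nabla_+\psi_-=\nabla_\circ\psi_\circ-\ad^*_{\psi_\circ}\psi_\circ+\tfrac12\big(\ad^*_{\psi_+}\psi_-+\ad^*_{\psi_-}\psi_+-[\psi_+,\psi_-]\big).$$
The term in parentheses is orthogonal to $\psi_-$.

Let $\varrho=r/E^\circ_\circ\sim t$. Then $e_\circ=\varrho^{-1}\partial_\vartheta$ and $e_+=n_+$, up to terms with components $O_3(z^\sigma)$. Hence
$$\ell\,g(\nabla_{e_\circ}e_+,e_\circ)=\ell\,g([e_\circ,e_+],e_\circ)=\ell e_+\log\varrho+O(z^\sigma).$$
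With \eqref{flat} and \eqref{table}, this gives
$$\ell\nabla_{e_\circ}e_\circ=\tfrac12\big(\ell e_+\log\varrho+O(z^\sigma)\big)e_-+O(z^{2\sigma})e_+,\qquad
\ell z^{1/2}\nabla_{e_+}(z^{-1/2}e_-)=O(z^\sigma)e_-+O(z^\sigma)e_\circ .$$
Also $\ell e_\circ$ is a combination of the fields $Z$ with coefficients $O(z^\sigma)$, so $\ell^2|e_\circ(\psi_\circ)|\lesssim cz^{2\sigma}$. Altogether,
$$\big|\ell e_+(\varrho^{1/2}|\underline\psi|)\big|\lesssim t^{1/2}\ju^{-1}cz^{2\sigma}\lesssim\ju^{-1/2}c(\ju)\,z^{\kappa-1/10}.$$

Along the integral curves of $\ell e_+$, $\log t$ increases at a rate comparable to $1$. By \eqref{du}, $z$ then decreases exponentially and $\ju$ changes by a bounded factor. Followed backwards, such a curve reaches $r=t/2$ or $\partial\Omega$. There $z$ is bounded below in terms of $\rho$ and $t_0$, so \eqref{sharp} holds. Since $\kappa>\frac1{10}$, integration gives \eqref{sharp} everywhere.

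\subsection{Causal geodesics}

Consider a causal geodesic of $\mathbf g$, of mass $\mathsf m\ge0$ and conserved momentum $\mathsf q$ in $x^3$. We divide the Hamiltonian $\mathbf g^{-1}+\mathsf m^2$ by $e^{2\phi}$. The projected curve $\Gamma$ then satisfies
$$\nabla_{\dot\Gamma}\dot\Gamma=-\tfrac12\nabla\mathcal W\pm\mathsf q\,(\iota_{\dot\Gamma}d\mathcal A)^\sharp,\qquad
g(\dot\Gamma,\dot\Gamma)=-\mathcal W,\qquad\mathcal W=\mathsf m^2e^{-2\phi}+\mathsf q^2e^{-4\phi}.$$
If $s$ is its parameter, the affine parameter of $\mathbf g$ is $\int e^{-2\phi}ds$. Geodesics of $g$ solve the same equations with $\mathsf q=0$ and $\mathcal W$ constant.

Write $\dot\Gamma=\ell(p^+e_++p^-e_-+p^\circ e_\circ)$, so that $(p^\circ)^2+\ell^{-2}\mathcal W=4p^+p^-$. Let $\cE=\theta^0(\dot\Gamma)=t(p^++zp^-)$. By \eqref{dtau},
$$\dot\tau\sim p^++z^\kappa p^-\lesssim t^{-\kappa}\cE,\qquad|\dot\phi|\lesssim\ep\dot\tau .$$
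By \eqref{zero} and \eqref{table},
$$|\omega^0{}_b(\dot\Gamma)\theta^b(\dot\Gamma)|\lesssim\ep t\big(z^\sigma p^++z^{2\sigma}\sqrt{p^+p^-}+z^{1+\sigma}p^-\big)(p^++p^-)\lesssim\ep\cE z^\kappa(p^++p^-)\lesssim\ep\cE\dot\tau .$$
The time and radial components of $\psi$ are $O(\ep tz^\sigma/\ell^2)$, and $\psi_\circ=O(\ep z^\sigma/\ell)$. Moreover $\mathsf q\,d\mathcal A$ is $O(\mathcal W^{1/2})$ times the Hodge dual of a component of $\psi\theta$. So the $\theta^0$ component of the force is at most
$$C\ep\big(tz^\sigma p^+p^-+z^\sigma\sqrt{p^+p^-}\,\cE\big)\lesssim\ep\cE\dot\tau .$$

Thus $|\dot\cE|\lesssim\ep\cE\dot\tau$. Along the curve, $\cE$ and $e^{|\phi|}$ therefore grow at most like $t^{C\ep}$. For small $\ep$, the derivative of $\tau$ with respect to either affine parameter is then bounded. On the other hand $\tau\to\infty$ along a future-inextendible causal curve, because the sets $\Omega_T$ are compact. So the affine parameters are unbounded, and Proposition \ref{prpgeo} is proved.\qed

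\appendix
\section{Propagation of the constraints}\label{appA}

We prove Proposition \ref{constr}. Contracting the first two equations of \eqref{red} with $Y$ gives
$$Y(\omega(Y)-\beta)=[\omega(Y)-\beta,\beta],\qquad Y(\theta(Y)-y)=(\omega(Y)-\beta)y-\beta(\theta(Y)-y).$$
So the gauge conditions propagate. Let
$$\Theta=d\theta+\omega\wedge\theta,\qquad\Delta=d\omega+\omega\wedge\omega-\cR,\qquad \mathcal C=\nabla_1\psi_2-\nabla_2\psi_1+[\psi_1,\psi_2].$$
By Cartan's formula, \eqref{red} now says that $\iota_Y\Theta=\iota_Y\Delta=0$. It also gives
$$F:=d(\psi\theta)+\tfrac12[\psi\theta\wedge\psi\theta]=\mathcal C\,\theta^1\wedge\theta^2+\psi_a\Theta^a .$$
Hence $\Theta$, $\Delta$ and $\mathcal C$ vanish at the points of the initial surface.

Let $d_\omega$ be the covariant exterior derivative. The Bianchi identities read
$$d_\omega\Theta=\Delta\wedge\theta,\qquad d_\omega\Delta=-d_\omega\cR,\qquad dF+[\psi\theta\wedge F]=0 .$$
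By \eqref{curv}, $d_\omega\cR$ is linear in $\Theta$ and $\nabla^aT_{ab}$. By the equation for $\Div\psi$,
$$\nabla^aT_{ab}=\psi^a\cdot\big(\nabla_a\psi_b-\nabla_b\psi_a+[\psi_a,\psi_b]\big),$$
which is linear in $\mathcal C$. So $\cL_Y\Theta=\iota_Yd\Theta$, $\cL_Y\Delta=\iota_Yd\Delta$ and $e_0\mathcal C$ are linear and homogeneous in $(\Theta,\Delta,\mathcal C)$. These quantities therefore vanish.\qed

\section{Existence in the exterior}

We use the coordinates and the frame of \eqref{ER}. Let $\cK=\{0\le t\le T_1+(1-\varsigma)r\}$. In Cartesian components, set
$$|F|_j=\sum_{|I|\le5}2^{j|I|}\sup_{\cK\cap\{2^{j-1}\le\jx\le2^{j+1}\}}|\partial^IF| .$$

\begin{prp}\label{ext}
Fix $\bg\phi$, $T_1>0$ and $0<\varsigma<1$. For $\dd$ small enough, the data have a smooth development on $\cK$, and
\begin{equation}\label{extest}
\begin{split}
\sup_j\big(|\theta-\bg\theta|_j+2^j|\omega-\bg\omega|_j\big)&+\Big(\sum_j4^j|\psi-\bg\psi|_j^2\Big)^{1/2}\\
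&+\sum_j\big(2^{-j}|(\theta-\bg\theta)(S)|_j+|(\omega-\bg\omega)(S)|_j\big)\le C\dd .
\end{split}
\end{equation}
\end{prp}

\begin{proof}
Let $H$ be the tensor $h$ with one index raised by the background metric. On vectors tangent to $t=0$ we take $\theta^0=0$ and $\theta^i=\bg\theta^i\circ(I+H)^{1/2}$. We let $\omega_{12}$ be the Levi-Civita form of this coframe, and $\omega_{i0}=K(\cdot,e_i)$. The constraint equations give the tangential equations of Proposition \ref{constr}. We solve \eqref{red} with $Y=\partial_t$, $y=\bg\theta(\partial_t)$ and $\beta=\bg\omega(\partial_t)$.

A bounded part of $\cK$ lies in a domain $\{0\le t\le(R_1-r)/2\}$. For $j$ large, the $j$-th dyadic part of $\cK$, rescaled by $2^{-j}$, lies in
$$\big\{0\le t\le\min\big((1-\varsigma/2)(r-\varsigma/10),\ (10-r)/2\big)\big\}.$$
There the rescaled background is a flat cone independent of $j$. These domains are compact, with space-like future boundary. Cauchy stability gives solutions on them, which agree on overlaps and are $O(\dd)$-close to the background in $H^7$. By the equations and $H^7\subset C^5$, this bounds the first term of \eqref{extest}.

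For $j$ large, $\bg\psi=0$ and the equation for $\psi$ has no inhomogeneous term. The energy estimate then bounds $\psi$ on each domain by its own data. This bounds the second term.

For the third term it is enough to consider large $j$. In the flat zone we have $\omega(\partial_t)=0$, $\theta^a(\partial_t)=e^{\gamma_\infty}\delta^a_0$, $\bg\omega(S)=0$ and $\bg\theta(S)=e^{\gamma_\infty}x$. So \eqref{frame} gives
$$\partial_t\big(\omega(S)\big)=\cR(\partial_t,S),\qquad\partial_t\big((\theta^a-\bg\theta^a)(S)\big)=e^{\gamma_\infty}\omega^a{}_0(S).$$
The source $\cR$ is quadratic in $\psi$, so its contribution is summable in $j$.

It remains to check summability at $t=0$, where $S=x^i\partial_i$. Since $(I+H)^{1/2}-I$ is divisible by $H$, the quantity $(\theta-\bg\theta)(S)$ is controlled by $h(x,\cdot)$. The quantity $\omega_{i0}(S)$ is controlled by $k(x,\cdot)$. For $\omega_{12}(S)$, let $\bar\nabla$ be the connection of $\bar g$ and $S^\flat=\bar g(S,\cdot)$. Then
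$$\omega^i{}_j(S)\,\theta^j(S)=\theta^i(\bar\nabla_SS)-S\big(\theta^i(S)\big),\qquad(\bar\nabla_SS)^\flat=\cL_SS^\flat-\tfrac12d\big(S^\flat(S)\big).$$
Here $S^\flat=e^{2\gamma_\infty}r\,dr+h(x,\cdot)$. So $\bar\nabla_SS-S$, and then $\omega_{12}(S)$, are controlled by $h(x,\cdot)$ and its first derivatives. The last two terms of \eqref{size} now give the required bound.
\end{proof}

\end{document}
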